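\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\rank}{\mathrm{rank}}
\newcommand{\loss}{\mathrm{loss}}

\begin{document}

\title{Truthful Approximations to the Rank-Optimal Assignment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the assignment of $n$ items to $n$ agents {\em without money}, when valuations are independent and uniformly distributed. An optimal assignment gives the average agent an item of constant rank, but it cannot be implemented in dominant strategies. Random serial dictatorship and the other standard truthful mechanisms have an average rank of about $\ln n$. We determine how much of this gap is due to truthfulness. We exhibit a truthful-in-expectation {\em ordinal} mechanism with expected average rank $\log^* n+O(1)$, and we prove that every such mechanism has expected average rank at least $\log^* n-O(1)$. We then exhibit a truthful-in-expectation {\em cardinal} mechanism with constant expected average rank, whose expected social welfare is within an additive constant of the optimum. In particular, constant average rank is compatible with dominant strategies, but only if the mechanism looks at more than the rankings.
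\end{abstract}

\section{Introduction}

We study the assignment problem of Hylland and Zeckhauser \cite{HZ79} in its standard random model. There are $n$ {\em agents} and $n$ {\em items}, and each agent must receive exactly one item. Agent $i$ has a private injective valuation function $u_i$ on the items. We write $r_i(b)$ for the {\em rank} of item $b$ in her ordering, her favorite item having rank $1$. A {\em mechanism} $J$ maps a profile ${\bf u}=(u_1,\ldots,u_n)$ of reports to a doubly stochastic matrix, whose entry $J_{ib}({\bf u})$ is the probability that $i$ receives $b$. By the Birkhoff--von Neumann theorem, such a matrix can be implemented as a lottery over assignments. There are no payments.

A mechanism is {\em truthful} (in expectation) if
\[ \sum_b u_i(b)J_{ib}(u_i,u_{-i})\ \geq\ \sum_b u_i(b)J_{ib}(\tilde u_i,u_{-i}) \]
for all $i$, $u_i$, $\tilde u_i$ and $u_{-i}$. It is {\em ordinal} if it depends on the rankings only, and otherwise we call it {\em cardinal}. For ordinal mechanisms, truthfulness is the usual strategy-proofness of the random assignment literature \cite{BM01}.

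Truthfulness is required on all profiles. Performance, on the other hand, is measured on a random profile in which the values $u_i(b)$ are independent and uniform in $[0,1]$, so that the rankings are independent uniform permutations. We consider the expected {\em average rank} and the expected {\em loss} of social welfare,
\[ \rank(J)=E\Big[\frac1n\sum_{i,b}J_{ib}({\bf u})\,r_i(b)\Big], \qquad
\loss(J)=E\Big[\sum_{i,b}J_{ib}({\bf u})\,(1-u_i(b))\Big]. \]
For ordinal mechanisms, the two agree up to a factor $n/(n+1)$.

Three simple mechanisms indicate the range of possibilities. A uniformly random assignment has average rank $(n+1)/2$. {\em Random serial dictatorship} lets the agents pick one at a time in random order. An agent who picks among $j$ items gets expected rank $(n+1)/(j+1)$, so the average rank is $\ln n+O(1)$. The mechanism that minimizes the sum of the ranks has average rank $O(1)$ \cite{Parviainen04,Nikzad22}, but it is not truthful. We ask for the smallest average rank that a truthful mechanism can have. To the best of our knowledge, neither an upper bound of $o(\log n)$ nor a superconstant lower bound was known.

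Our first main result is a truthful ordinal mechanism with average rank at most $\log^* n+36$. It works as follows. {\em Cut every item into two halves. Hand out the first halves by a serial dictatorship in which the early agents have quotas close to $1$ and the late agents have extremely small quotas. Hand out the second halves in the same way, with the order of the agents reversed. Choose the quotas so that the two quotas of each agent add up to $1$.} We complement this with a negative result: every truthful ordinal mechanism has average rank at least $\log^* n-6$. The optimal average rank is thereby determined up to an additive constant.

Our second main result is that the barrier disappears for cardinal mechanisms. We construct a truthful mechanism whose loss and average rank are both $O(1)$. This is optimal up to a constant factor, since even the welfare-maximizing assignment has loss $\pi^2/6+o(1)$ \cite{Aldous01}.

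\subsection{Background, related research and discussion}

The logarithmic average rank of truthful assignment is classical. Frieze and Pittel \cite{FP95} and Knuth \cite{Knuth96} established it for top trading cycles, which with random endowments is equivalent to random serial dictatorship \cite{Knuth96,AS98}. Bade \cite{Bade20} proved that every deterministic, strategy-proof, non-bossy and Pareto optimal mechanism becomes random serial dictatorship when the roles of the agents are permuted at random. All those mechanisms therefore have exactly the same average rank. Deferred acceptance with random priorities also has an average rank of about $\ln n$ \cite{Pittel89}.

The closest earlier work is that of Nikzad \cite{Nikzad22}. He showed that the rank-optimal assignment has constant average rank, that it cannot be implemented in dominant strategies, and that it can be implemented by a {\em Bayesian} incentive compatible mechanism. Ortega and Klein \cite{OK23} compared it with deferred acceptance and top trading cycles, and viewed the difference as the cost of strategy-proofness in school choice. These results concern particular mechanisms, and they leave open what the whole class of dominant strategy mechanisms can achieve. Multiplicative welfare guarantees have been studied in the worst case \cite{FFZ14} and for random valuations \cite{GZ19,CGH26}. In our model random serial dictatorship already obtains a $1-o(1)$ fraction of the optimal welfare, so it is the additive loss that distinguishes mechanisms.

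Our approach has parallels in the work of Filos-Ratsikas and Miltersen \cite{FM14} on truthful voting, which does not address average rank. Their key idea is that truthfulness in expectation survives mixing, so that one can combine truthful lotteries of very different reach, each of which covers the weakness of the other. In their mechanism, a lottery over a voter's top $\sqrt m$ candidates is mixed with a lottery over all $m$ candidates. In ours, an agent receives a large share of items near the top of her list, mixed with a tiny share that reaches far down her list. Like them, we test ordinal mechanisms on {\em quasi-combinatorial} valuations, which are nearly $0/1$-valued. Finally, they separated cardinal from ordinal mechanisms for three candidates by means of the {\em quadratic lottery} of Feige and Tennenholtz \cite{Feige10}. In that lottery, a voter who accepts more of her middle candidate gets less of her best candidate and also less of her worst. Our cardinal mechanism offers the same kind of trade, and here it yields an unbounded separation.

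The new difficulty is that an assignment must use up every item exactly. In \cite{FM14} each component of the mixture is a mechanism in its own right. Our two components are not, as each of them gives the agents very unequal amounts, and only their sum is feasible. Proposition \ref{prop-onepass} shows that serving the agents in a single pass cannot beat the logarithm.

Some further ingredients have precedents. Reversing the picking order is familiar from drafts. A draft is manipulable \cite{BC12}, and we avoid this by giving the two passes separate stocks. Using probability in place of money is the basis of the cardinal mechanisms of \cite{CGG13,Abebe20}. A tower-like decrease in the amount of unfinished work also occurs in parallel load balancing \cite{LW11}.

Our results have two limitations. The mechanisms are not ex post Pareto optimal, and we have not tried to optimize the constants, so we make no claim about markets of practical size.

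\subsection{Organization of paper}

Section \ref{sec-prel} introduces two-pass mechanisms and proves some basic lemmas. Section \ref{sec-ord} contains the matching bounds for ordinal mechanisms, and Section \ref{sec-card} contains the cardinal mechanism. Open problems are collected in Section \ref{sec-conc}.

\section{Preliminaries}\label{sec-prel}

Let $T_0=1$ and $T_{s+1}=2^{T_s}$. Then $\log^* n$ is the least $s$ with $T_s\geq n$. A {\em bundle} is a nonnegative vector $x$ indexed by the items, and its {\em size} is $\sum_b x_b$. With $\ell_i(b)=1-u_i(b)$, the {\em rank cost} of $x$ to agent $i$ is $\sum_b x_br_i(b)$, and its {\em loss} is $\sum_b x_b\ell_i(b)$.

\begin{lemma}\label{lem-convert}
(a) If a random bundle depends only on the ranking of agent $i$ and on the valuations of the other agents, then its expected loss to $i$ is its expected rank cost divided by $n+1$. In particular, $\loss(J)=\frac{n}{n+1}\rank(J)$ for ordinal $J$.

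(b) For every mechanism $J$, we have $\rank(J)\leq 2\,\loss(J)+5$.
\end{lemma}
\begin{proof}
The $r$th smallest of the numbers $\ell_i(b)$ has mean $r/(n+1)$ and is independent of the ranking. This gives (a).

For (b), let $\Delta_i=\max_b(r_i(b)-2n\ell_i(b))$. It suffices to show that $E[\Delta_i]\leq 5$. Let $k\geq 0$ be an integer, and let $X_j$ be the number of items with $\ell_i(b)<j/(2n)$. If $\Delta_i>k$, then $X_j\geq k+j$ for some $j\in\{1,\ldots,n\}$. Since $E[2^{X_j}]\leq e^{j/2}$, Markov's inequality gives
\[ \Pr[\Delta_i>k]\leq\sum_{j\geq1}2^{-k-j}e^{j/2}\leq 5\cdot 2^{-k}. \]
Hence $E[\Delta_i]\leq\sum_{k\geq 0}\min(1,5\cdot2^{-k})\leq 5$.
\end{proof}

Call a mechanism {\em one-pass} if there is an order of the agents such that the lottery of each agent depends only on her own report and those of her predecessors.

\begin{proposition}\label{prop-onepass}
Every convex combination $J$ of one-pass mechanisms has $\rank(J)\geq\frac12\ln n$.
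\end{proposition}
\begin{proof}
It is enough to treat a single one-pass mechanism. What the predecessors of the $j$th last agent leave over has size $j$ and is independent of her ranking. She therefore receives one of her top $r$ items with probability at most $rj/n$. Her expected rank is at least $\sum_{r\geq0}\max(0,1-rj/n)\geq n/(2j)$. Now average over $j$.
\end{proof}

Our mechanisms make two passes. A {\em quota sequence} is a sequence $q_1,\ldots,q_n$ in $[0,1]$ with $q_p+q_{n+1-p}=1$ for all $p$. A {\em pass} starts with a {\em stock} of $1/2$ of every item and visits the agents one at a time. The agent in position $p$ is shown a nonempty compact {\em menu} of bundles of size $q_p$, all contained in the current stock. This menu may depend on the choices made earlier in the same pass, and on no other information about the reports. She is given the bundle in the menu that is best according to her report, with ties broken by a fixed rule, and this bundle is removed from the stock. A {\em two-pass mechanism} runs the same pass twice on separate stocks, once in the order $1,\ldots,n$ and once in the order $n,\ldots,1$. Each agent receives the sum of her two bundles.

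An agent chooses {\em greedily} from a part of the stock, called the {\em pool}, if her menu consists of all bundles of size $q_p$ contained in the pool. She then goes down her ranking and takes as much of each item as she can until her quota is filled.

\begin{lemma}\label{lem-twopass}
Every two-pass mechanism is a truthful mechanism. If all choices are greedy, it is ordinal.
\end{lemma}
\begin{proof}
Agent $i$ receives a total of $q_i+q_{n+1-i}=1$. The quotas add up to $n/2$, so each pass exhausts its stock. The outcome is therefore doubly stochastic. Neither of an agent's two menus depends on her report, and a truthful report gives her a best bundle from each. A greedy choice depends on the ranking only.
\end{proof}

Both passes have the same expected cost, so we shall analyze just one of them. We repeatedly use the fact that, within a pass, an agent's valuation is independent of everything that happened before her turn. If anonymity is desired, the agents can first be permuted at random. This affects neither truthfulness nor our bounds.

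\subsection{Quasi-combinatorial valuations}

The negative result uses only one consequence of truthfulness, which goes back to Gibbard \cite{Gibbard77}. It is obtained by looking at valuations that are close to the indicator of a set.

\begin{lemma}\label{lem-local}
Let $J$ be truthful and ordinal, and fix an agent $i$ and the reports of the others. For every set $U$ of items there is a number $f(U)$ such that, whenever $i$ ranks $U$ above all other items, she receives an item of $U$ with probability $f(U)$.
\end{lemma}
\begin{proof}
Take two rankings with $U$ on top, and let $p$ and $p'$ be the resulting probabilities of receiving an item of $U$. For every $\epsilon>0$, there is a valuation that induces the first ranking and is within $\epsilon$ of the indicator of $U$ on every item. Truthfulness for this valuation gives $p+\epsilon\geq p'-\epsilon$. So $p\geq p'$, and equality follows by symmetry.
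\end{proof}

\section{Mechanisms and negative results for the ordinal case}\label{sec-ord}

When quotas are small, all items in the pool are consumed at nearly the same rate, and the cost of nearly emptying the pool is governed by its largest entry. The next lemma makes this precise.

\begin{lemma}\label{lem-block}
Suppose that a block of consecutive agents, all with quotas at most $w$, choose greedily from a pool that initially contains at most $c\leq 1/2$ of each item. Let $W$ be the size of the pool they leave behind, and let $L=\ln\frac{n+1}{2W+1}$. Then their expected total rank cost is at most
\[ (n+1)\big(c+2\sqrt{cwL}+2wL\big). \]
\end{lemma}
\begin{proof}
Call an item {\em alive} if the pool contains a positive amount of it. At least $2W$ items are alive at the end. Agents with quota $0$ can be ignored.

Consider an agent with quota $q$, and let $m$ and $m'$ be the numbers of alive items before and after her turn. Her bundle is determined by her relative order of the alive items. Conditioned on this order, the $k$th alive item has expected rank $k(n+1)/(m+1)$. She exhausts every item that she takes from, except possibly the last, so she only uses the first $1+m-m'$ alive items. Her expected rank cost is thus at most
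\begin{equation}\label{eq-agent}
(n+1)\,E\Big[\frac{q}{m+1}+w\,\frac{m-m'}{m+1}\Big].
\end{equation}
Since $\frac{m-m'}{m+1}\leq\ln\frac{m+1}{m'+1}$, the second terms in the bracket add up to at most $wL$ over the block.

For the first terms, fix $\lambda>0$ and let $\Phi=1+\sum_{b\text{ alive}}e^{\lambda c_b}$, where $c_b$ is the current amount of $b$ in the pool. Note that $\Phi\geq m+1$. The agent's first alive item is uniformly random. It either loses $q$ or ceases to be alive, and no term of $\Phi$ increases. So, given the state before her turn, the new value $\Phi'$ satisfies
\[ E[\Phi']\ \leq\ \Phi-(1-e^{-\lambda q})\frac{\Phi-1}{m}\ \leq\ \Phi\Big(1-\frac{1-e^{-\lambda q}}{m+1}\Big). \]
By Jensen's inequality, $\ln\Phi$ drops in expectation by at least $(1-e^{-\lambda q})/(m+1)$. Moreover, $1-e^{-\lambda q}\geq\lambda q/(1+\lambda q)\geq \lambda q/(1+\lambda w)$. We have $\Phi\leq(n+1)e^{\lambda c}$ at the start and $\Phi\geq 2W+1$ at the end, so the total drop of $\ln \Phi$ is at most $\lambda c+L$. Hence the first terms in (\ref{eq-agent}) have expected sum at most $(1+\lambda w)(c+L/\lambda)$. The infimum of this over $\lambda>0$ is $c+2\sqrt{cwL}+wL$, which completes the proof.
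\end{proof}

A block with quota $w$ can therefore reduce the pool to an exponentially small fraction, roughly $e^{-1/w}$, at constant cost per agent of the market. The next block can then make do with exponentially smaller quotas.

\begin{theorem}\label{thm-upper}
For every $n$, there is a truthful ordinal mechanism $J$ with $\rank(J)\leq\log^* n+36$.
\end{theorem}
\begin{proof}
For $n<64$, a uniformly random assignment will do. So let $n\geq 64$ and $S=\log^* n$, and note that $n\geq 2^{S+2}$. For $1\leq i\leq n/2$, let $s(i)$ be the largest $s\leq S$ with $i\leq n/2^s$, and put
\[ q_{n+1-i}=T_{s(i)}^{-2},\qquad q_i=1-T_{s(i)}^{-2}. \]
If $n$ is odd, the middle quota is $1/2$. Let $J$ be the two-pass mechanism in which everybody chooses greedily from the whole stock. By Lemma \ref{lem-twopass}, it is truthful and ordinal.

Let block $0$ consist of the first $\lceil n/2\rceil$ positions. For $1\leq s\leq S$, let block $s$ consist of the positions $n+1-i$ with $s(i)=s$. The blocks are visited in the order $0,1,\ldots,S$, and the quotas in block $s$ are at most $w_s=T_s^{-2}$. For $s\geq1$, block $s$ has at least $n/2^{s+1}-1\geq n/2^{s+2}$ positions.

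Let $L_s$ be the value of $L$ in Lemma \ref{lem-block} for block $s$. If $s<S$, the stock left by block $s$ covers the quotas of block $s+1$, so it has size $W\geq n/(2^{s+3}T_{s+1}^2)$. Using $2W\leq n$ and $s+2\leq 2T_s$, we get
\[ L_s\leq\ln\frac{n}{2W}\leq(s+2+2T_s)\ln 2\leq 3T_s. \]
Also, $L_S=\ln(n+1)\leq T_S$. So $w_sL_s\leq 3/T_s$ for every block. Applying Lemma \ref{lem-block} with $c=1/2$ to all blocks of both passes gives
\[ \rank(J)\leq\frac{n+1}{n}\sum_{s=0}^S\Big(1+\frac{2\sqrt6}{\sqrt{T_s}}+\frac{12}{T_s}\Big). \]
Since $\sum_{s\geq0}T_s^{-1/2}<2.47$ and $\sum_{s\geq 0}T_s^{-1}<1.82$, this is at most $(1+1/n)(S+35)\leq S+36$.
\end{proof}

We now turn to the negative result. For a mechanism $J$, let $H(r)$ be the probability that a uniformly chosen agent receives an item of rank greater than $r$, on a random profile. Then $H$ is nonincreasing and $\rank(J)=\sum_{r\geq0}H(r)$. About an $e^{-k}$ fraction of the items are in nobody's top $k$, and they have to go to somebody. A truthful ordinal mechanism cannot push an agent down her list only in those cases where one of these items comes next. We show that, as a consequence, it pays about one unit on every window of ranks from $k$ to $8^k$.

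\begin{lemma}\label{lem-window}
Let $J$ be truthful and ordinal, let $k\geq1$ be an integer, and let $K=8^k$. If $n\geq 2^{10k}$, then
\[ \sum_{r=k}^{K-1}H(r)\geq 1-5\cdot2^{-k}. \]
\end{lemma}
\begin{proof}
Let $\sigma$ denote the sum. Let $B$ be the set of items that no agent has in her top $k$, and let $B_i\supseteq B$ be the set of items that no agent other than $i$ has in her top $k$. Put
\[ \mu=E[|B|]=n(1-k/n)^n,\qquad \mu'=E[|B_i|]=\mu/(1-k/n). \]
A given agent has two given items outside her top $k$ with probability $\frac{(n-k)(n-k-1)}{n(n-1)}\leq(1-k/n)^2$. So the events $b\in B_i$ are pairwise negatively correlated, and the variance of $|B_i|$ is at most $\mu'$.

Fix $i$ and the reports of the other agents. This determines $B_i$, as well as the function $f$ of Lemma \ref{lem-local}. Let $h_i(r)$ be the average of $1-f(U)$ over all sets $U$ of $r$ items. This is the conditional probability that $i$ receives an item of rank greater than $r$, so $\sum_iE[h_i(r)]=nH(r)$.

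If her top $r$ items form the set $U$ and $b$ comes next, she receives $b$ with probability at most $1-f(U)$. Each pair $(U,b)$ with $b\notin U$ occurs with probability $1/\big(\binom nr(n-r)\big)$. Hence, for {\em every} item $b$,
\begin{equation}\label{eq-notarget}
\Pr[\,r_i(b)=r+1\text{ and $i$ receives }b\mid u_{-i}\,]\leq\frac{h_i(r)}{n-r}.
\end{equation}
Let $G_i=\sum_{r=k}^{K-1}h_i(r)$, so that $0\leq G_i\leq K$ and $\sum_iE[G_i]=n\sigma$. By (\ref{eq-notarget}), the unconditional probability that $i$ receives an item of $B_i$ with rank in $\{k+1,\ldots,K\}$ is at most $E[|B_i|G_i]/(n-K)$. By the variance bound,
\[ E[|B_i|G_i]\leq\mu'E[G_i]+K\,E\big[\big||B_i|-\mu'\big|\big]\leq\mu'E[G_i]+K\sqrt{\mu'}. \]

Every item of $B$ goes to some agent $i$. It then belongs to $B_i$, and its rank is either in $\{k+1,\ldots,K\}$ or greater than $K$. The expected number of agents with rank greater than $K$ is $nH(K)\leq n\sigma/(K-k)$. Therefore
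\begin{equation}\label{eq-count}
\mu\leq\frac{n}{n-K}\big(\mu'\sigma+K\sqrt{\mu'}\big)+\frac{n\sigma}{K-k}.
\end{equation}
Put $\epsilon=2^{-k}$. We have $k/n\leq K/n\leq\epsilon^7$. Since $1-x\geq4^{-x}$ on $[0,1/2]$, we also have $\mu\geq n4^{-k}$. It follows that
\[ \frac{1}{(1-K/n)(1-k/n)}\leq1+\epsilon,\qquad \frac{n}{(K-k)\mu}\leq2\epsilon,\qquad
\frac{n}{n-K}\cdot\frac{K\sqrt{\mu'}}{\mu}\leq\frac{2K}{\sqrt\mu}\leq2\epsilon. \]
Dividing (\ref{eq-count}) by $\mu$ gives $1\leq(1+3\epsilon)\sigma+2\epsilon$, so $\sigma\geq1-5\epsilon$.
\end{proof}

\begin{theorem}\label{thm-lower}
Every truthful ordinal mechanism $J$ has $\rank(J)\geq\log^* n-6$.
\end{theorem}
\begin{proof}
Let $S=\log^* n$; we may assume $S\geq5$. Put $k_1=1$ and $k_{s+1}=8^{k_s}$. Then $10k_s\leq T_{s+2}$. This holds for $s=1$, and it follows inductively from $10k_{s+1}\leq2^{10k_s}$. For $s\leq S-4$, we thus have $2^{10k_s}\leq T_{s+3}<n$, and Lemma \ref{lem-window} applies with $k=k_s$. The windows are disjoint and $H(0)=1$, so
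\[ \rank(J)\geq1+\sum_{s=1}^{S-4}\big(1-5\cdot2^{-k_s}\big)\geq S-6. \qedhere \]
\end{proof}

\begin{corollary}\label{cor-ord}
Among truthful ordinal mechanisms, the optimal average rank and the optimal loss are both $\log^* n+O(1)$.
\end{corollary}
\begin{proof}
Combine Theorems \ref{thm-upper} and \ref{thm-lower} with Lemma \ref{lem-convert}(a).
\end{proof}

\section{A mechanism for the cardinal case}\label{sec-card}

Each block in Theorem \ref{thm-upper} costs a constant because a few unlucky items are still almost untouched when the block begins. By Lemma \ref{lem-block}, the blocks would be cheap if the {\em largest} entry of the pool decreased geometrically. A cardinal mechanism can arrange this, because it can steer agents toward particular items, which is what (\ref{eq-notarget}) rules out for ordinal ones. We attach a little of a uniform lottery to an agent's default bundle, and we waive it if she takes some of an overstocked item. The further an item is behind schedule, the smaller is the share we ask her to take, and so the more agents are willing to take it.

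We call this procedure a {\em trimming round}. It involves $N$ consecutive agents, each with quota $w$. It uses a pool with largest entry $c\leq1/2$ and a separate {\em reserve} that initially contains $4w$ of every item. At the end of the round, whatever remains of the reserve is added to the pool.

The {\em plain menu} offers $w$ of any one item of which the reserve still contains at least $w$. If $c<2w$, all $N$ agents get the plain menu. Otherwise, call an item $b$ {\em heavy} as long as its current amount $c_b$ in the pool exceeds $c/2$. When $t$ agents of the round remain to be served, define the {\em slack} of a heavy item and a potential by
\[ d_b=\frac{2t}{N}-\frac{2c_b-c}{c},\qquad \Psi=\sum_{b\text{ heavy}}\frac1{d_b}. \]
Put $\Psi^*=Nw/(128c)$ and $g=80c/N$. The round is {\em on track} until the first time that $\Psi>\Psi^*$, and from then on all agents get the plain menu. While the round is on track, let $F$ be the set of non-heavy items of which the reserve contains at least $w$. The menu then consists of the following bundles, for all $f\in F$ and all heavy $b$.
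\begin{itemize}
\item The {\em default}: $w-g$ of item $f$ together with $g/|F|$ of every item in $F$, all from the reserve.
\item The {\em offer for $b$}: $a_b=wd_b/2$ of item $b$ from the pool, and $w-a_b$ of item $f$ from the reserve.
\end{itemize}

\begin{lemma}\label{lem-trim}
Suppose that $n\geq64$, $N\leq n$ and $Nw\geq40$, and that the pool has size at most $Nw/512$. Then the trimming round is well defined for all reports. On random valuations, the expected total loss of its agents is at most $2w+40c$, and the expected largest entry of the pool after the round is at most $\frac34c+6w$.
\end{lemma}
\begin{proof}
At most $nw$ is ever taken from the reserve, so it contains at least $w$ of at least $2n/3$ items at all times. An agent with the plain menu therefore has expected loss at most $2w/n$. This settles the case $c<2w$, so assume $c\geq2w$.

\medskip\noindent{\em The menus are feasible.}
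The number of heavy items is at most $Nw/(256c)=\Psi^*/2$, which is at most $n/512$. So $|F|\geq n/2$. Initially all slacks are at least $1$, and hence $\Psi\leq\Psi^*/2$. If all slacks are positive and $\Psi\leq\Psi^*$, then
\begin{equation}\label{eq-slack}
d_b\geq1/\Psi^*\geq256/N\quad\text{for all heavy }b.
\end{equation}
A slack decreases by at most $2/N$ per agent. By induction, all slacks are positive while the round is on track, and also immediately after every step made on track. Slacks are smaller than $2$, so $0<a_b<w\leq c/2<c_b$. Also, $g\leq40/N\leq w$. Thus all bundles on the menu have size $w$ and are available.

\medskip\noindent{\em The loss is small.}
Consider an agent who is served on track, and omit her index. Let $\ell^*$ be the minimum and $\bar\ell$ the average of $\ell(f)$ over $f\in F$. She could take the default, so her expected loss is at most
\[ wE[\ell^*]+gE[\bar\ell]\leq 2w/n+40c/N. \]
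Summing over the $N$ agents gives the bound on the loss.

\medskip\noindent{\em Offers are accepted often.}
With the best choice of $f$, the loss of the default is $w\ell^*+g(\bar\ell-\ell^*)$, and the loss of the offer for $b$ is $w\ell^*+a_b(\ell(b)-\ell^*)$. Put $\theta_b=32c/(Nwd_b)$. Then $a_b\theta_b=g/5$ for every heavy $b$, and $\sum_b\theta_b\leq1/4$ because $\Psi\leq\Psi^*$.

Let $\mathcal G$ be the event that $\ell^*\leq8/n$ and $\bar\ell\geq3/8$. The first condition fails with probability at most $e^{-4}$. By Chebyshev's inequality, the second fails with probability at most $64/(12|F|)\leq1/6$. So $\Pr[\mathcal G]\geq1/2$. On $\mathcal G$ we have $\bar\ell-\ell^*\geq1/4$.

For a heavy item $b$, let $\mathcal E_b$ be the event that $\ell(b)\leq\theta_b$ while $\ell(b')>\theta_{b'}+8/n$ for all other heavy items $b'$. It is independent of $\mathcal G$, since $F$ contains no heavy item. Its probability is at least $\theta_b(1-\frac14-\frac{8}{512})\geq\theta_b/2$. On $\mathcal G\cap\mathcal E_b$, the loss of the offer for $b$ exceeds $w\ell^*$ by at most $g/5$. For every other offer the excess is greater than $g/5$, and for the default it is at least $g/4$. Hence, given the current state,
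\begin{equation}\label{eq-accept}
\Pr[\text{the offer for $b$ is accepted}]\geq\frac{\theta_b}{4}=\frac{8c}{Nwd_b}.
\end{equation}

\medskip\noindent{\em The round stays on track with probability at least $1/2$.}
Consider a step made on track and a heavy item with slack $d$. Let $d'=d-2/N$. By (\ref{eq-slack}), $d'\geq d/2$. If the offer for this item is not accepted, its term in $\Psi$ increases by
\[ \frac1{d'}-\frac1d\leq\frac4{Nd^2}. \]
If the offer is accepted, then either the item stops being heavy, or its slack becomes $d'+\eta d$ with $\eta=w/c\leq1/2$. In both cases, the term is smaller than it would otherwise have been by at least
\[ \frac{\eta d}{d'(d'+\eta d)}\geq\frac{\eta}{2d}. \]
By (\ref{eq-accept}), this happens with probability at least $8/(N\eta d)$. So the expected change of the term is at most $4/(Nd^2)-4/(Nd^2)=0$. No item ever becomes heavy during the round. Thus $\Psi$, stopped when the round leaves the track, is a nonnegative supermartingale. It starts at or below $\Psi^*/2$, so it exceeds $\Psi^*$ with probability at most $1/2$.

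Suppose that all $N$ agents are served on track. An item that is still heavy at $t=0$ would then have positive slack, which is impossible by the definition of $d_b$. So with probability at least $1/2$, the largest entry of the pool has dropped to at most $c/2$, and it never exceeds $c$. Adding the remainder of the reserve increases it by at most $4w$.
\end{proof}

The mechanism alternates between trimming rounds, which reduce the largest entry of the pool, and greedy blocks, which reduce its size.

\begin{theorem}\label{thm-card}
There is a constant $C$ such that, for every $n$, some truthful mechanism $J$ has $\loss(J)\leq C$ and $\rank(J)\leq C$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem-convert}(b), it is enough to bound the loss, and we may assume that $n$ is large. Let $S=\lceil\log_4\ln(n+1)\rceil$. For $1\leq s\leq S$, put
\[ N_s=\Big\lfloor\frac{n}{2^{s+2}}\Big\rfloor,\qquad w_s=\frac{8^{-s}}{40},\qquad W_s=\frac{N_sw_s}{512},\qquad
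v_s=\frac{W_s+4nw_s-N_sw_s-W_{s+1}}{N_s}, \]
with $W_{S+1}=0$. For large $n$, we have $N_s\geq n/2^{s+3}$ and $N_sw_s\geq40$ for all $s\leq S$. It follows that $0\leq v_s\leq4nw_s/N_s\leq4^{-s}$.

Let $P=2\sum_sN_s\leq n/2$. The last $P$ positions of a pass form stages $1,\ldots,S$, in this order. Stage $s$ consists of $N_s$ positions with quota $w_s$, followed by $N_s$ positions with quota $v_s$. The first $P$ positions get the complementary quotas, and all remaining positions get quota $1/2$. This is a quota sequence.

For each $s$, we set aside a reserve of $4w_s$ of every item. This is possible because $\sum_s4w_s<1/2$. The rest of the stock is the initial pool. The first $n-P$ agents choose greedily from the pool. In stage $s$, the first $N_s$ agents play a trimming round with the $s$th reserve, and the other $N_s$ agents choose greedily from the pool.

The quotas of the last $P$ positions add up to $W_1+4n\sum_sw_s$. The first $n-P$ agents can therefore be served from the pool, and they leave a pool of size $W_1$. By the choice of $v_s$, stage $s$ turns a pool of size $W_s$ into a pool of size $W_{s+1}$, whatever the reports are. So the hypotheses of Lemma \ref{lem-trim} hold in every stage. The resulting two-pass mechanism $J$ is well defined, and it is truthful by Lemma \ref{lem-twopass}.

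It remains to bound the loss of one pass. By Lemmas \ref{lem-convert}(a) and \ref{lem-block}, together with $2\sqrt{cwL}\leq c+wL$, a greedy block has expected loss at most $2c+3wL$, given the state at its start. For the first $n-P$ agents this is $O(1)$, since $W_1=\Omega(n)$.

Let $c_s$ be the largest entry of the pool at the start of stage $s$, and let $c'_s$ be the largest entry after its trimming round. Then $c_1\leq1/2$ and $c_{s+1}\leq c'_s$. By Lemma \ref{lem-trim}, $E[c'_s]\leq\frac34E[c_s]+6w_s$. Consequently, $\sum_sE[c_s]$ and $\sum_sE[c'_s]$ are bounded by an absolute constant. The expected loss of stage $s$ is at most
\[ 2w_s+40E[c_s]+2E[c'_s]+3v_sL_s,\qquad\text{where } L_s=\ln\frac{n+1}{2W_{s+1}+1}. \]
For $s<S$, we have $W_{s+1}=\Omega(16^{-s}n)$, so $v_sL_s=O(s4^{-s})$. For $s=S$, we have $v_SL_S\leq4^{-S}\ln(n+1)\leq1$. The sum over all stages is therefore $O(1)$.
\end{proof}

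Together with Corollary \ref{cor-ord}, this shows that the best truthful cardinal mechanism outperforms all truthful ordinal mechanisms by a factor of $\Theta(\log^* n)$. This is true even for average rank, an objective that depends on the rankings alone.

\section{Conclusion}\label{sec-conc}

Truthfulness does not force the logarithmic average rank of random serial dictatorship. The optimum is $\log^* n+O(1)$ for ordinal mechanisms and $\Theta(1)$ for cardinal ones. Our mechanisms give up ex post Pareto optimality, and their truthfulness rests on taking expectations. Can a truthful and ex post Pareto optimal mechanism have average rank $o(\log n)$? Can a deterministic one? By the theorem of Bade \cite{Bade20}, a deterministic Pareto optimal example would have to be bossy. For cardinal mechanisms, it would be interesting to know the optimal constant, and in particular whether the loss must stay bounded away from the unconstrained optimum $\pi^2/6$.

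\begin{thebibliography}{99}

\bibitem{AS98}
A.~Abdulkadiro\u{g}lu and T.~S\"onmez.
Random serial dictatorship and the core from random endowments in house allocation problems.
{\em Econometrica}, 66(3):689--701, 1998.

\bibitem{Abebe20}
R.~Abebe, R.~Cole, V.~Gkatzelis, and J.~D. Hartline.
A truthful cardinal mechanism for one-sided matching.
In {\em SODA 2020}, pages 2096--2113, 2020.

\bibitem{Aldous01}
D.~J. Aldous.
The $\zeta(2)$ limit in the random assignment problem.
{\em Random Structures and Algorithms}, 18(4):381--418, 2001.

\bibitem{Bade20}
S.~Bade.
Random serial dictatorship: The one and only.
{\em Mathematics of Operations Research}, 45(1):353--368, 2020.

\bibitem{BM01}
A.~Bogomolnaia and H.~Moulin.
A new solution to the random assignment problem.
{\em Journal of Economic Theory}, 100(2):295--328, 2001.

\bibitem{BC12}
E.~Budish and E.~Cantillon.
The multi-unit assignment problem: Theory and evidence from course allocation at Harvard.
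{\em American Economic Review}, 102(5):2237--2271, 2012.

\bibitem{CGH26}
I.~Caragiannis, V.~Gkatzelis, and S.~Homrighausen.
The distortion of prior-independent $b$-matching mechanisms.
arXiv:2602.11404, 2026.

\bibitem{CGG13}
R.~Cole, V.~Gkatzelis, and G.~Goel.
Mechanism design for fair division: Allocating divisible items without payments.
In {\em EC 2013}, 2013.

\bibitem{Feige10}
U.~Feige and M.~Tennenholtz.
Responsive lotteries.
In {\em SAGT 2010}, pages 150--161, 2010.

\bibitem{FFZ14}
A.~Filos-Ratsikas, S.~K.~S. Frederiksen, and J.~Zhang.
Social welfare in one-sided matchings: Random priority and beyond.
In {\em SAGT 2014}, 2014.

\bibitem{FM14}
A.~Filos-Ratsikas and P.~B. Miltersen.
Truthful approximations to range voting.
In {\em WINE 2014}, pages 175--188, 2014.

\bibitem{FP95}
A.~Frieze and B.~Pittel.
Probabilistic analysis of an algorithm in the theory of markets in indivisible goods.
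{\em Annals of Applied Probability}, 5(3):768--808, 1995.

\bibitem{GZ19}
Y.~Gao and J.~Zhang.
Average-case analysis of the assignment problem with independent preferences.
In {\em IJCAI 2019}, 2019.

\bibitem{Gibbard77}
A.~Gibbard.
Manipulation of schemes that mix voting with chance.
{\em Econometrica}, 45(3):665--681, 1977.

\bibitem{HZ79}
A.~Hylland and R.~Zeckhauser.
The efficient allocation of individuals to positions.
{\em Journal of Political Economy}, 87(2):293--314, 1979.

\bibitem{Knuth96}
D.~E. Knuth.
An exact analysis of stable allocation.
{\em Journal of Algorithms}, 20(2):431--442, 1996.

\bibitem{LW11}
C.~Lenzen and R.~Wattenhofer.
Tight bounds for parallel randomized load balancing.
In {\em STOC 2011}, 2011.

\bibitem{Nikzad22}
A.~Nikzad.
Rank-optimal assignments in uniform markets.
{\em Theoretical Economics}, 17(1):25--55, 2022.

\bibitem{OK23}
J.~Ortega and T.~Klein.
The cost of strategy-proofness in school choice.
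{\em Games and Economic Behavior}, 141:515--528, 2023.

\bibitem{Parviainen04}
R.~Parviainen.
Random assignment with integer costs.
{\em Combinatorics, Probability and Computing}, 13(1):103--113, 2004.

\bibitem{Pittel89}
B.~Pittel.
The average number of stable matchings.
{\em SIAM Journal on Discrete Mathematics}, 2(4):530--549, 1989.

\end{thebibliography}

\end{document}
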